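\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\title{Exact Lagrangian cobordisms that are not cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lagrangian cobordism, exact Lagrangian, plus construction, homology sphere}
\subjclass[2020]{53D12 (Primary) 57R80, 57R65, 57R17 (Secondary)}

\begin{document}

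\begin{abstract}
We disprove the conjecture of Biran and Cornea that every exact Lagrangian cobordism is Hamiltonian isotopic to a suspension. For each $n\geq5$, we construct an embedded exact cobordism, in a Weinstein manifold of dimension $2n$, from a homology sphere that is not simply connected to the standard sphere. For $n\geq7$ we prove more generally that Quillen's plus construction on a closed Lagrangian, in any symplectic manifold, is realized by an embedded Lagrangian cobordism whenever the perfect subgroup dies in the ambient manifold. As a consequence, we determine which maps of fundamental groups are induced by the ends of exact spin cobordisms with vanishing Maslov class. This answers the injectivity question of Barraud and Su\'arez.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $X$ be a Weinstein manifold of dimension $2n$, and write $I=[0,1]$. A Hamiltonian isotopy carrying a closed Lagrangian $L_0\subset X$ to $L_1$ sweeps out a Lagrangian cobordism $W\subset T^*I\times X$ in the sense of Arnold~\cite{Ar}, called its suspension. If $L_0$ is exact, so is $W$. By the work of Biran and Cornea~\cite{BC1,BC2}, the two ends of any embedded exact cobordism are isomorphic in the Fukaya category. In 2012 they made the following conjecture, which is recorded in~\cite{Su}.

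\begin{conjecture}[Biran--Cornea]
Every exact Lagrangian cobordism $W:L_0\to L_1$ is Hamiltonian isotopic to a suspension.
\end{conjecture}

In particular, $W$ should be diffeomorphic to a cylinder. Tanaka~\cite{Ta} proved that $W$ is an h-cobordism when $X$ is a simply connected cotangent bundle. Su\'arez~\cite{Su} proved that an exact spin cobordism with $n\geq5$ is a cylinder, provided that the maps
\begin{equation}\label{eq:diagram}
\pi_1L_0\longrightarrow\pi_1W\longleftarrow\pi_1L_1
\end{equation}
are isomorphisms. This theorem is sometimes quoted without the proviso. Barraud and Su\'arez~\cite{BS} showed that the maps~\eqref{eq:diagram} are always surjective. They left injectivity open, and they expected every weakly exact spin cobordism with $n\geq5$ to be a cylinder. Monotone cobordisms that are not suspensions appear in~\cite{Hi}, but to our knowledge no exact example was known. The recent counterexample to the nearby Lagrangian conjecture~\cite{OA} is of a different nature, since it is diffeomorphic to the zero section.

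We show that the conjecture fails for every $n\geq5$, and that $L_0$ and $L_1$ need not even be homotopy equivalent. The smooth cobordisms we use come from Quillen's plus construction, which kills a perfect normal subgroup of the fundamental group by handles of index $2$ and $3$ without changing homology. Such handles can be attached to a Lagrangian by ambient surgery, or antisurgery~\cite{ALP,DR,Ha,Hi}. However, each handle creates a double point in the outgoing end. Removing these double points presents two difficulties.

First, the double points are the critical points of a function on a cobordism whose ends have different fundamental groups, so Morse theory does not cancel them. We arrange that this function has the form $f(x)-w^2$. Exchanging the variable $w$ with its conjugate momentum replaces it by a function of the form $f(x)+\zeta^2$, with the same critical points. The new function lives on an s-cobordism, and there the critical points do cancel. That one extra variable can have this effect goes back to Mazur~\cite{Ma}. Stabilization by quadratic forms is also the basis of stable Morse theory~\cite{EG,Da}.

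Second, the handle attachment and the cancellation must be composed along an immersed Lagrangian. A cylinder over an immersed Lagrangian is not embedded, so concatenation is not available. Here we compose without slowing down, by interpolating generating functions, in a way that resembles the composition of Kapota and Solomon~\cite{KS}. We keep the two sheets at each double point moving relative to one another until the double point has disappeared. They are then separated in the cotangent direction of $I$. We use their pullback of Lagrangians over a base manifold, which gives the whole local model by an explicit formula. We do not use their horn-filling theorem, which concerns immersed cobordisms.

\subsection{Statements of results}

Manifolds are smooth. Cobordisms are compact and connected, with closed connected ends. Spin manifolds are oriented.

\begin{definition}\label{def:cobordism}
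Let $X$ be a symplectic manifold, and let $t$ be the coordinate on $I$. A \emph{Lagrangian over $I$} is a properly embedded Lagrangian $W\subset T^*I\times X$ such that $\partial W=W\cap t^{-1}\{0,1\}$ and $t|_W$ has no critical points on $\partial W$. Its \emph{ends} are the Lagrangian immersions $W\cap t^{-1}(i)\to X$ for $i=0,1$.

We call $W$ a \emph{Lagrangian cobordism} $L_0\to L_1$ if it is compact and coincides with $I\times L_i$ near $t=i$, where $L_0,L_1\subset X$ are embedded and $I\subset T^*I$ is the zero section. If $X$ has a Liouville form $\lambda$, we call $W$ \emph{exact} if the sum of $\lambda$ and the canonical form of $T^*I$ is exact on $W$.
\end{definition}

Thus Lagrangian cobordisms are embedded and have cylindrical ends, as in~\cite{BC1,Su}, while Lagrangians over $I$ have the more general ends allowed in~\cite{KS}. The Maslov class of $W$ is regarded as an element of $H^2(T^*I\times X,W;\Z)$. The following theorem disproves the conjecture. The proof is given in Section~\ref{sec:counter}.

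\begin{theorem}\label{thm:counter}
For every $n\geq5$ there exist a simply connected Weinstein manifold $X$ of dimension $2n$ and an exact Lagrangian cobordism $W:\Sigma\to S$ in $T^*I\times X$ such that:
\begin{enumerate}
\item $\Sigma$ is an integral homology sphere with $\pi_1\Sigma\neq1$.
\item $S$ is diffeomorphic to $S^n$.
\item $W$ is simply connected and spin, and its Maslov class vanishes.
\end{enumerate}
The manifold $X$ is obtained from $T^*\Sigma$ by attaching Weinstein $2$-handles, and $\Sigma$ is the zero section.
\end{theorem}

By~\cite{BC2}, it follows that closed exact Lagrangians that are isomorphic in the Fukaya category can have different fundamental groups; compare~\cite{Ki}. A closed exact Lagrangian in a cotangent bundle is homotopy equivalent to the zero section~\cite{Ab,Kr}, and Theorem~\ref{thm:counter} shows that this fails after subcritical handles are attached. Handles attached over a contractible patch of the base are studied in~\cite{HK}. Ours are attached along essential loops.

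\begin{definition}
A smooth cobordism $W:L\to L'$ is a \emph{plus cobordism} if the inclusion $L'\to W$ is a simple homotopy equivalence. Its \emph{kernel} is the kernel of $\pi_1L\to\pi_1W$.
\end{definition}

If $\dim L\geq5$, the kernels of plus cobordisms are exactly the perfect normal subgroups of $\pi_1L$ that are normally generated by finitely many elements; see Lemmas~\ref{lem:plus} and~\ref{lem:exist}. The next theorem says that the obvious necessary condition for a plus cobordism to be Lagrangian is also sufficient. It is proved in Section~\ref{sec:plusproof}.

\begin{theorem}\label{thm:plus}
Let $X$ be any symplectic manifold of dimension $2n\geq14$, and let $L\subset X$ be a closed connected embedded Lagrangian. A plus cobordism starting at $L$ is diffeomorphic, relative to $L$, to a Lagrangian cobordism in $T^*I\times X$ if and only if its kernel maps trivially to $\pi_1X$. If $L$ is exact, is spin, or has vanishing Maslov class, then the Lagrangian cobordism has the same property.
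\end{theorem}

\begin{corollary}\label{cor:sphere}
In a simply connected symplectic manifold of dimension at least $14$, every Lagrangian integral homology sphere is Lagrangian cobordant to a Lagrangian homotopy sphere.
\end{corollary}

Finally, we determine exactly how injectivity can fail in~\eqref{eq:diagram}. The necessity of the condition below follows from~\cite{Su}. Its sufficiency is new.

\begin{theorem}\label{thm:groups}
Let $n\geq7$, and let $G_0\to G\leftarrow G_1$ be homomorphisms of finitely presented groups. The following are equivalent.
\begin{enumerate}
\item The diagram is isomorphic to~\eqref{eq:diagram} for some exact spin Lagrangian cobordism with vanishing Maslov class in some Weinstein manifold of dimension $2n$.
\item Both homomorphisms are surjective with perfect kernel.
\end{enumerate}
\end{theorem}

We make no claim for $n\leq4$. Nor do we decide whether an exact cobordism that is diffeomorphic to a cylinder must be Hamiltonian isotopic to a suspension.

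\subsection{Outline}

In Section~\ref{sec:top} we show that the critical points of a function on a plus cobordism cancel after one stabilization. In Section~\ref{sec:model} we use this to build an embedded Lagrangian over $I$ in a cotangent bundle. In Section~\ref{sec:embed} we insert this model along a given Lagrangian (Theorem~\ref{thm:attach}). Section~\ref{sec:proofs} deduces the results stated above. Appendix~\ref{app} reviews the existence and uniqueness of smooth plus cobordisms.

\section{Plus cobordisms and stabilization}\label{sec:top}

\subsection{Basic properties}

\begin{lemma}\label{lem:plus}
Let $W:L\to L'$ be a plus cobordism with kernel $P$.
\begin{enumerate}
\item The homology and cohomology of $(W,L)$ vanish with coefficients in any local system on $W$.
\item The map $\pi_1L\to\pi_1W$ is onto, and $P$ is perfect and finitely normally generated.
\item A continuous map defined on $L$ extends over $W$ if and only if it kills $P$.
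\item Let $E\to W$ be a fiber bundle whose fiber has the homotopy type of a Lie group. Then every section over $L$ extends over $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds for $(W,L')$, and hence for $(W,L)$ by Poincar\'e duality. By (1), the preimage of $L$ in the universal cover of $W$ is connected and has $H_1=0$. Its fundamental group is $P$. This gives (2), since $\pi_1W$ is finitely presented.

A map that kills $P$ extends over the relative $2$-skeleton, and the higher obstructions vanish by (1). This proves (3). In (4), the section selects a component of the fiber, which is invariant under $\pi_1W$ by (2). That component is a simple space, so all obstructions lie in groups that vanish by (1).
\end{proof}

Let $B:V\to V'$ be a cobordism of dimension $n-1$, let $L$ be a closed connected $n$-manifold, and let $e:V\times\R^2\to L$ be an embedding. Define
\[
W(B,e)=(I\times L)\cup(B\times D^2),
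\]
where $V\times D^2$ is attached to $\{1\}\times L$ by $e$ and corners are rounded.

\begin{lemma}\label{lem:thicken}
If $B$ is a plus cobordism with kernel $P$, then $W(B,e)$ is a plus cobordism whose kernel is the normal closure of $e_*P$.
\end{lemma}

\begin{proof}
Set $T=(B\times S^1)\cup(V'\times D^2)$. The outgoing end $L'$ is obtained from $L$ by replacing $e(V\times D^2)$ with $T$, and $W(B,e)$ collapses onto $L'\cup_T(B\times D^2)$. The inclusions of $V'\times D^2$ in $T$ and in $B\times D^2$ are simple homotopy equivalences. Hence so is $T\to B\times D^2$, and so is $L'\to W(B,e)$. Van Kampen's theorem gives the kernel.
\end{proof}

\begin{remark}\label{rem:morse}
We will twice use the following standard observation. Let $F$ be a Morse function on a cobordism. Suppose its critical points lie in a submanifold $B$, which is a cobordism for $F|_B$ starting in the lower boundary. Suppose also that $F=F|_B+|z|^2$ near $B$, where $z\in\R^k$ is a normal coordinate. For a metric that is a product near $B$, the descending discs of $F$ are those of $F|_B$. So the handles of $F$ are the handles of $F|_B$ multiplied by $D^k$, and the cobordism is obtained by attaching $B\times D^k$ to a collar of its lower boundary.
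\end{remark}

\subsection{Admissible cobordisms}

\begin{definition}\label{def:admissible}
Let $B:V\to V'$ be a plus cobordism, and set
\[
N=\bigl(V'\times(-\infty,-1]\bigr)\cup B\cup\bigl(V\times[0,\infty)\bigr).
\]
A \emph{height function} is a Morse function $f:N\to\R$ that is the projection to the second factor on the two attached cylinders and maps the interior of $B$ to $(-1,0)$. We call $B$ \emph{admissible} if there exist a height function $f$ and a function $h\in C_c^\infty(N\times\R)$ such that
\begin{equation}\label{eq:nocrit}
f(x)+\zeta^2+h(x,\zeta)
\end{equation}
has no critical points on $N\times\R$.
\end{definition}

\begin{prop}\label{prop:admissible}
A plus cobordism $B:V\to V'$ is admissible in each of the following cases.
\begin{enumerate}
\item $\dim B\geq5$.
\item $V'=S^3$, and $B$ is obtained from a collar of $V'$ by attaching $k$ handles of index $1$ and then $k$ handles of index $2$, where the $i$-th attaching circle is freely homotopic to the $i$-th free generator.
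\end{enumerate}
\end{prop}

\begin{proof}
Choose a height function $f$, which in case (2) induces the given handles. Put $F(x,\zeta)=f(x)+\zeta^2$ and
\[
E=\{(x,\zeta)\mid -1\leq F\leq0,\ |\zeta|\leq2\}.
\]
This compact manifold with corners contains all critical points of $F$ in its interior. Its sides $|\zeta|=2$ lie over the cylinder $V'\times(-\infty,-1]$, so $F$ identifies each side with $V'\times[-1,0]$. Its lower boundary $E_-=E\cap F^{-1}(-1)$ is $V'\times[-2,2]$. Its upper boundary $E_+=E\cap F^{-1}(0)$ is the double of $f^{-1}[-4,0]\cong B$ along $V$. It suffices to find a function $F'$ on $E$ that has no critical points and equals $F$ near $\partial E$, since we can then take $h=F'-F$.

By Remark~\ref{rem:morse}, $E$ is obtained from a collar of $E_-$ by attaching $B\times D^1$ along $V'\times D^1$. Hence $E_-\to E$ is a simple homotopy equivalence, and the projection $E\to N$ is a homotopy equivalence. Since $\pi_1V\to\pi_1B$ is onto, we have
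\[
\pi_1E_+=\pi_1B*_{\pi_1V}\pi_1B=\pi_1B,
\]
and $\pi_1E_+\to\pi_1E$ is an isomorphism. By duality, $E$ is an s-cobordism relative to its sides. In case (1) we have $\dim E\geq6$, and the s-cobordism theorem~\cite{Mi2} provides $F'$.

In case (2), the level set of $F$ between the critical points of index $1$ and $2$ has dimension $4$. Homotopic links of circles in a $4$-manifold are isotopic. So we may assume that the $i$-th attaching circle meets the $i$-th belt sphere transversely in one point and misses the other belt spheres. The cancellation theorem~\cite[Theorem~5.4]{Mi1} now provides $F'$.
\end{proof}

\section{The local model}\label{sec:model}

\subsection{Pullbacks of a Lagrangian plane}

Let $(s,\sigma;u,\eta)$ be the canonical coordinates on $T^*\R\times T^*\R$. Define an embedded plane $\cD$ by
\[
(s,\sigma;u,\eta)=(v^2+w^2,\ v;\ 2vw,\ w),\qquad(v,w)\in\R^2.
\]
We regard $\cD$ as a Lagrangian over the $s$-axis. Its slices for $s>0$ are figure-eight curves, and it is a form of the null-cobordism of the Whitney immersion~\cite{ALP}. Let $g:A\to\R$ be a smooth function with $0$ as a regular value. The pullback $g^*\cD$ in the sense of~\cite[Section~2.3]{KS} is the map
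\begin{equation}\label{eq:pullback}
\begin{aligned}
\{(a,v,w)\mid v^2+w^2=g(a)\}&\longrightarrow T^*A\times T^*\R=T^*(A\times\R),\\
(a,v,w)&\longmapsto(a,\ v\,dg_a;\ 2vw,\ w).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:double}
The map~\eqref{eq:pullback} is a proper Lagrangian immersion. Its double points are the pairs $(a,\pm\sqrt{g(a)},0)$ with $dg_a=0$ and $g(a)>0$.
\end{lemma}

\begin{proof}
The canonical form pulls back to $v\,dg+w\,d(2vw)=d(\tfrac23v^3+2vw^2)$, and the projection to $A$ is proper. A vector in the kernel of the differential is a multiple of $\partial_v$, which is tangent to the source only where $v=0$. There its image has components $dg_a$ and $2w$. These do not both vanish, since $w=0$ implies $g(a)=0$.

Two distinct points with the same image have the same $a$ and $w$, and hence opposite nonzero $v$. Their images agree exactly when $dg_a=0$ and $w=0$.
\end{proof}

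For $|u|<s$ define
\[
S_\pm(s,u)=\tfrac13\bigl((s+u)^{3/2}\pm(s-u)^{3/2}\bigr).
\]
Since $\sqrt{s+u}+\sqrt{s-u}\geq\sqrt{2s}$, we have
\begin{gather}
\partial_sS_+=\partial_uS_-=\tfrac12\bigl(\sqrt{s+u}+\sqrt{s-u}\bigr)\geq\sqrt{s/2},\label{eq:large}\\
\partial_uS_+=\partial_sS_-=\frac{u}{\sqrt{s+u}+\sqrt{s-u}},\qquad|\partial_uS_+|\leq\frac{|u|}{\sqrt{2s}}.\label{eq:small}
\end{gather}

\begin{lemma}\label{lem:sheets}
Over the open set $\Omega_g=\{(a,u)\mid|u|<g(a)\}$, the Lagrangian $g^*\cD$ consists of the graphs of the differentials of the four functions $\pm S_+(g(a),u)$ and $\pm S_-(g(a),u)$.
\end{lemma}

\begin{proof}
The equations $s=v^2+w^2$ and $u=2vw$ are equivalent to $(v\pm w)^2=s\pm u$. For $|u|<s$ their four solutions $(v,w)$ are $\pm(\partial_sS_+,\partial_uS_+)$ and $\pm(\partial_sS_-,\partial_uS_-)$. Substitute these in~\eqref{eq:pullback}.
\end{proof}

\subsection{Cancellation without slowing down}

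Fix an admissible cobordism $B:V\to V'$, with $N$, $f$ and $h$ as in Definition~\ref{def:admissible}. Set
\[
Y=N\times\R,\qquad\Lambda=f^*\cD\subset T^*Y.
\]
Since $\{f\geq0\}=V\times[0,\infty)$, the Lagrangian $\Lambda$ is the product of the zero section of $T^*V$ with $\cD$. We identify it with $V\times\R^2$ using the coordinates $(v,w)$. It is properly embedded, and it meets the zero section $Y$ exactly in $V\times\{0\}$, which we denote by $V$.

\begin{prop}\label{prop:model}
There exists a Lagrangian $\cW\subset T^*I\times T^*Y$ over $I$ such that:
\begin{enumerate}
\item Its end at $0$ is $\Lambda$, and its end at $1$ is embedded.
\item It coincides with $I\times\Lambda$ outside a compact set.
\item The critical points of $t|_{\cW}$ lie in a copy of $B$ that meets the end $\Lambda$ along $V$. Near this copy, $\cW$ has coordinates $(x,z)\in N\times\R^2$ in which $t$ is a positive constant times $|z|^2-f(x)$. On $\Lambda$, the coordinate $z$ is a positive constant times $(v,w)$.
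\end{enumerate}
\end{prop}

\begin{proof}
Let $K\subset N\times\R$ be the support of $h$. Choose $c\geq1$ such that $|f|<c$ and $|\zeta|<c$ on $K$. Choose a smooth function $\tau:I\to[0,1]$ that vanishes near $[0,\frac12]$ and satisfies $\tau(1)=1$. These choices are independent of the parameter $R\geq4c$, which we will take large.

\emph{Step 1: attaching the handles.} Choose a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,c]$, vanishes near $+\infty$, and satisfies $R|\chi'|<1$. Define $g:I\times N\to\R$ by
\[
g(t,x)=g_t(x)=f(x)+Rt\,\chi(f(x)).
\]
We have $dg_t=(1+Rt\chi'(f))\,df$, so $g_t$ has the same critical points as $f$. At these points $\partial_tg=R$. Hence $g$ has no critical points, and $g^*\cD$ is embedded by Lemma~\ref{lem:double}.

The critical values of $g_0=f$ are negative and those of $g_1$ are positive. So $g^*\cD$ is a Lagrangian over $I$ with ends $\Lambda$ and $g_1^*\cD$. It satisfies (2), because $f$ is proper, $g<0$ where $f<-R$, and $g=f$ where $f$ is large. The critical points of $t$ are the points with $v=w=0$ and $df_x=0$. Where $f<c$, the equation of the source reads $Rt=v^2+w^2-f(x)$. This gives (3) with $z=(v,w)$.

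The double points of $g_1^*\cD$ lie over the points $(x,0)\in Y$ with $df_x=0$. Each such point belongs to $K$, since otherwise it would be a critical point of~\eqref{eq:nocrit}.

\emph{Step 2: changing two sheets.} Consider the compact set
\[
K_R=\bigl\{(t,x,u)\bigm|t\geq\tfrac12,\ \bigl(x,u/(2\sqrt R)\bigr)\in K\bigr\}\subset I\times Y.
\]
On $K_R$ we have
\begin{equation}\label{eq:range}
g=f+Rt\geq R/4,\qquad|u|\leq2c\sqrt R.
\end{equation}
So $K_R\subset\Omega_g$ for large $R$. Define $\Phi:\Omega_g\to\R$ by
\[
\Phi(t,x,u)=S_+(g(t,x),u)+\sqrt R\,\tau(t)\,h\bigl(x,u/(2\sqrt R)\bigr).
\]
Let $\cW$ be obtained from $g^*\cD$ by replacing the two sheets generated by $\pm S_+(g,u)$ in Lemma~\ref{lem:sheets} with the graphs of $\pm d\Phi$. This changes the immersion only over $K_R$, and it does not change the source or its projection to $I\times Y$. Thus $\cW$ is a properly immersed Lagrangian that satisfies (2) and (3), and its end at $0$ is $\Lambda$. By Step 1, any double point of $\cW$ or of its end at $1$ lies over $K_R$.

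\emph{Step 3: $\cW$ is embedded.} By~\eqref{eq:large}, \eqref{eq:small} and~\eqref{eq:range}, the following estimates hold on $K_R$:
\begin{gather}
|\partial_u\Phi|\leq2\sqrt2\,c+\tfrac12\max|\partial_\zeta h|,\qquad\partial_uS_-(g,u)\geq\sqrt{R/8},\label{eq:separate}\\
\partial_t\Phi\geq R\sqrt{R/8}-\sqrt R\,\max|\tau'|\,\max|h|.\label{eq:speed}
\end{gather}
For large $R$, estimate~\eqref{eq:separate} shows that the coordinate $\eta$ separates the sheets generated by $\pm S_-$ from each other and from the sheets generated by $\pm\Phi$. The right side of~\eqref{eq:speed} is positive for large $R$, so the cotangent coordinate of $I$ separates the sheets generated by $\Phi$ and $-\Phi$. Hence $\cW$ is embedded.

\emph{Step 4: the end at $1$ is embedded.} The separation by $\eta$ persists in the end. So it suffices to show that $\Phi(1,\cdot,\cdot)$ has no critical points in $K_R\cap\{t=1\}$. Put
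\[
F_R(x,\zeta)=R^{-1/2}\,\Phi(1,x,2\sqrt R\,\zeta).
\]
On $K$ we have
\[
dF_R=R^{-1/2}(\partial_sS_+)\,df+2(\partial_uS_+)\,d\zeta+dh,
\]
where the derivatives of $S_+$ are evaluated at $(R+f(x),2\sqrt R\,\zeta)$. By~\eqref{eq:large} and~\eqref{eq:small}, we have $R^{-1/2}\partial_sS_+\to1$ and $\partial_uS_+\to\zeta$ uniformly on $K$ as $R\to\infty$. Thus $dF_R$ converges uniformly on $K$ to the differential of~\eqref{eq:nocrit}, which vanishes nowhere. So $dF_R$ has no zeros on $K$ for large $R$, which proves (1).
\end{proof}

\begin{remark}
For $1/R\leq t\leq1/2$, the slice of $\cW$ has one double point for each critical point of $f$. Only the cotangent coordinate of $I$ separates the two branches of $\cW$ there. If we slowed $\cW$ to rest between attaching the handles and cancelling the double points, it would no longer be embedded.
\end{remark}

\subsection{Compression}

For $a\geq1$, set
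\[
Z_a=f^{-1}[-a,0]\times\{0\}\subset Y\subset T^*Y.
\]
This is an isotropic copy of $B$, and $Z_a\cap\Lambda=V$.

\begin{lemma}\label{lem:compress}
There exists $a\geq1$ such that, for every neighborhood $O$ of $Z_a$ in $T^*Y$, the Lagrangian $\cW$ in Proposition~\ref{prop:model} can be chosen to coincide with $I\times\Lambda$ outside a compact subset of $T^*I\times O$.
\end{lemma}

\begin{proof}
Start with any $\cW$. Let $C\subset T^*Y$ be the projection of the compact set in Proposition~\ref{prop:model}(2), and choose $a\geq1$ with $f\geq-a$ on $C$. For small $\delta>0$, extend the product structure of the cylinder to $f^{-1}[-\delta,\infty)=V\times[-\delta,\infty)$, with $f=s$. Give $N$ a metric that is a product there.

For $0<\eps<1$, choose a diffeomorphism $\beta_\eps$ of $[-\delta,\infty)$ that is the identity near $-\delta$, equals $\eps^2s$ for $s\geq0$, and satisfies $\beta_\eps'\geq\eps^2$. Extend it by the identity to a diffeomorphism of $N$. Together with $u\mapsto\eps^2u$, this defines a diffeomorphism of $Y$. Let $\rho_\eps$ be its cotangent lift followed by multiplication of covectors by $\eps^3$.

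The map $\rho_\eps$ multiplies the symplectic form by $\eps^3$. It preserves $\Lambda$, where it acts by $(v,w)\mapsto(\eps v,\eps w)$. Hence the image of $\cW$ under the product of $\rho_\eps$ with multiplication by $\eps^3$ on $T^*I$ again satisfies Proposition~\ref{prop:model}. Moreover, $\rho_\eps$ multiplies the norm of each covector by at most $\eps$, preserves $f^{-1}[-a,0]$ in the base $N$, and multiplies $u$ and the positive values of $f$ by $\eps^2$. So $\rho_\eps(C)\subset O$ for small $\eps$.
\end{proof}

\section{Embedding the model}\label{sec:embed}

The following theorem is the main result of this section.

\begin{theorem}\label{thm:attach}
Let $L$ be a closed connected embedded Lagrangian in a symplectic manifold $(X,\omega)$ of dimension $2n$. Let $B:V\to V'$ be an admissible cobordism of dimension $n-1$, and let $e:V\times\R^2\to L$ be an embedding. Suppose that the kernel of $B$ maps trivially to $\pi_1X$. Then there is a Lagrangian cobordism starting at $L$ that is diffeomorphic to $W(B,e)$ relative to $L$.
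\end{theorem}

\subsection{Extension of a Weinstein chart}

We use the h-principle of Gromov and Lees~\cite{Gr,Le} in its relative form; see also~\cite{EM}. Let $Y$ be an $n$-manifold and $V\subset Y$ a closed submanifold. Let $j:Y\to X$ be a smooth map covered by a fiberwise injective bundle map $TY\to TX$ with Lagrangian image, which equals $dj$ near $V$. Suppose that $[j^*\omega]=0$ in $H^2(Y,V;\R)$. Then there is a Lagrangian immersion $Y\to X$ that equals $j$ near $V$.

\begin{prop}\label{prop:chart}
Assume the hypotheses of Theorem~\ref{thm:attach}, and let $a\geq1$. There exist an open neighborhood $O$ of $Z_a$ in $T^*Y$ and a symplectic embedding $\varphi:O\to X$ such that $\varphi^{-1}(L)=O\cap\Lambda$ and $\varphi=e$ on $O\cap\Lambda$.
\end{prop}

\begin{proof}
Write $Z=Z_a$. Apply Weinstein's neighborhood theorem to $\Lambda$ and to $L$. We obtain a neighborhood $O_0$ of $V$ in $T^*Y$ and a symplectic embedding $\varphi_0:O_0\to X$ that equals $e$ on $O_0\cap\Lambda$ and satisfies $\varphi_0^{-1}(L)=O_0\cap\Lambda$. The restriction of $\varphi_0$ to $O_0\cap Y$ is a Lagrangian embedding that meets $L$ only along $V$.

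The pair $(Y,V)$ is homotopy equivalent to $(B,V)$. By Lemma~\ref{lem:plus}(3), the germ of $\varphi_0|_Y$ along $V$ extends to a map $j:Y\to X$. The space of linear injections $\R^n\to\R^{2n}$ with Lagrangian image is homotopy equivalent to $U(n)$. So Lemma~\ref{lem:plus}(4) provides the bundle map required by the h-principle. Finally, $H^2(Y,V;\R)=0$ by Lemma~\ref{lem:plus}(1). We obtain a Lagrangian immersion $\iota:Y\to X$ that equals $\varphi_0$ near $V$.

We claim that, after a perturbation supported away from $V$,
\begin{equation}\label{eq:generic}
\iota|_Z\text{ is injective},\qquad\iota^{-1}(L)\cap Z=V.
\end{equation}
Extend $\iota$ to a local symplectomorphism $\tilde\iota$ on a neighborhood of the zero section of $T^*Y$. We consider the Lagrangian immersions $\tilde\iota\circ dk$, where $k$ is small and ranges over a finite dimensional subspace of $C_c^\infty(Y\setminus V)$. Let $U$ be a compact neighborhood of $V$ in $Z$ on which $\iota=\varphi_0$. Condition~\eqref{eq:generic} holds with $U$ in place of $Z$, and it continues to hold for small $k$. There is also $d>0$ such that all these immersions separate distinct points of $Z$ at distance less than $d$.

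It remains to treat the points $y\in Z\setminus\operatorname{int}U$, and the pairs consisting of such a point $y$ and a point $y'\in Z$ at distance at least $d$ from it. Functions $k$ supported near $y$ move the image of $y$ in every direction of $X$ and fix the image of $y'$. Here directions tangent to $\iota(Y)$ are obtained by also precomposing with diffeomorphisms of $Y$ supported near $y$, which we include among the perturbations. By compactness, a finite dimensional family of perturbations makes evaluation at these points transverse to $L$, and evaluation at these pairs transverse to the diagonal of $X\times X$. Since
\[
\dim Z+\dim L=2n-1,\qquad2\dim Z=2n-2,
\]
Sard's theorem gives an arbitrarily small perturbation satisfying~\eqref{eq:generic}.

Now $\iota$ embeds a neighborhood of $Z$ in $Y$. By the relative form of Weinstein's theorem, it extends to a symplectic embedding $\varphi$ of a neighborhood of $Z$ in $T^*Y$ that equals $\varphi_0$ on a neighborhood $O_0'$ of $V$; compare~\cite[Section~3.6]{KS}. The compact set $Z\setminus O_0'$ is disjoint from $\Lambda$ and from $\varphi^{-1}(L)$. Choose a neighborhood $O_1$ of it with the same property, and set $O=O_0'\cup O_1$.
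\end{proof}

\subsection{Gluing and cylindrical ends}

A Lagrangian over $I$ can be brought to rest at an end that is embedded.

\begin{lemma}\label{lem:slow}
Let $W$ be a compact Lagrangian over $I$ whose ends $L_0,L_1$ are embedded. Then there is a Lagrangian cobordism $L_0\to L_1$ that is diffeomorphic to $W$ relative to its ends.
\end{lemma}

\begin{proof}
Choose $\delta>0$ such that $t|_W$ has no critical values outside $(2\delta,1-2\delta)$. Let $\kappa:I\to I$ be a smooth function that equals $0$ on $[0,\delta]$, equals $1$ on $[1-\delta,1]$, has positive derivative in between, and is the identity on $[2\delta,1-2\delta]$. Write points of $W$ as $q=(t(q),\xi(q);x(q))$. By~\cite[Section~2.3]{KS}, the pullback $\kappa^*W$ is the Lagrangian immersion
\[
\{(r,q)\in I\times W\mid\kappa(r)=t(q)\}\to T^*I\times X,\qquad(r,q)\mapsto\bigl(r,\kappa'(r)\xi(q);x(q)\bigr).
\]
It is injective where $\kappa'>0$ because $W$ is embedded. Where $\kappa'=0$ it is the product of an interval with $L_0$ or $L_1$. Since $W$ is a product over $[0,2\delta]$ and over $[1-2\delta,1]$ as a smooth manifold, the source is diffeomorphic to $W$.
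\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attach}]
Take $a$ from Lemma~\ref{lem:compress}, and take $\varphi:O\to X$ from Proposition~\ref{prop:chart}. Choose $\cW$ that coincides with $I\times\Lambda$ outside a compact subset of $T^*I\times O$. Since $\varphi^{-1}(L)=O\cap\Lambda$, the set
\[
W=(\mathrm{id}\times\varphi)\bigl(\cW\cap(T^*I\times O)\bigr)\ \cup\ \bigl(I\times(L\setminus\varphi(O))\bigr)
\]
is a compact Lagrangian over $I$. Its end at $0$ is $L$, and its end at $1$ is embedded by Proposition~\ref{prop:model}(1). By Proposition~\ref{prop:model}(3) and Remark~\ref{rem:morse}, applied to the function $t$, it is obtained from a collar of $L$ by attaching $B\times D^2$. The attaching map is $e$, up to a rescaling of $\R^2$. So $W\cong W(B,e)$, and Lemma~\ref{lem:slow} completes the proof.
\end{proof}

\section{The Lagrangian plus construction}\label{sec:proofs}

In this section we prove Theorems~\ref{thm:counter}, \ref{thm:plus} and~\ref{thm:groups}.

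\subsection{Exactness and the ambient manifold}

\begin{lemma}\label{lem:inherit}
Let $W$ be a Lagrangian cobordism that coincides with $I\times L$ near some value of $t$, and suppose that $L\to W$ is an isomorphism on integral homology. If $L$ is exact, is spin, or has vanishing Maslov class, then $W$ has the same property.
\end{lemma}

\begin{proof}
Restriction gives isomorphisms $H^*(W)\cong H^*(L)$ and $H^*(T^*I\times X,W)\cong H^*(X,L)$ with any constant coefficients. They carry the Liouville class, the classes $w_1,w_2$ and the Maslov class of $W$ to those of $L$.
\end{proof}

\begin{lemma}\label{lem:ambient}
Let $L$ be a closed connected oriented manifold of dimension $n\geq3$. Attaching Weinstein $2$-handles to the disc cotangent bundle of $L$ and completing, one can obtain a simply connected Weinstein manifold $X_L$ in which $L$ is exact and has vanishing Maslov class.
\end{lemma}

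\begin{proof}
Represent generators of $\pi_1L$ by disjoint embedded circles. A unit conormal field along each circle lifts it to an isotropic circle in the unit cotangent bundle. Attach a Weinstein $2$-handle along each lift~\cite{CE}. The result is simply connected, and the Liouville form still vanishes on $L$.

The group $H_2(X_L,L)$ is freely generated by the cores of the handles, extended radially to $L$. Their Maslov indices are even because $L$ is oriented. The framings of each handle form a torsor over $\pi_1U(n-2)=\Z$, and the generator changes the Maslov index of that core by $2$. Choose the framings for which all these indices vanish.
\end{proof}

\subsection{The counterexample}\label{sec:counter}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $M$ be Mazur's contractible $4$-manifold~\cite{Ma}. It is obtained from $S^1\times D^3$ by attaching a $2$-handle along a circle homotopic to the generator, and $\partial M$ is a homology sphere that is not simply connected. Write $\partial M=H\cup D^3$, where $H$ is the complement of an open ball. Then $H$ is acyclic and $\pi_1H\neq1$. Define
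\[
\Sigma=\partial(H\times D^{n-2}),\qquad V=\partial(H\times D^{n-4}).
\]
The manifold $\Sigma$ bounds an acyclic manifold, so it is a homology sphere. Since $H\times D^{n-2}$ has a handle decomposition with indices at most $2$, we have $\pi_1\Sigma\cong\pi_1H$. The inclusion $D^{n-4}\subset D^{n-2}$ embeds $V$ in $\Sigma$ with trivial normal bundle, giving $e:V\times\R^2\to\Sigma$. Since $V$ contains a copy of $H$, the map $\pi_1V\to\pi_1\Sigma$ is onto.

Remove the interior of $H\times D^{n-4}$ from $\partial(M\times D^{n-4})$. What remains is
\[
C=(M\times S^{n-5})\cup_{D^3\times S^{n-5}}(D^3\times D^{n-4}).
\]
It has boundary $V$, and it is contractible because $D^3\to M$ is a homotopy equivalence. Removing an open ball from the interior of $C$, we obtain a simply connected plus cobordism $B:V\to S^{n-2}$. For $n\geq6$ it is admissible by Proposition~\ref{prop:admissible}(1). For $n=5$, the manifold $C$ is the boundary connected sum of $M$ and its mirror image. So $B$ is admissible by Proposition~\ref{prop:admissible}(2) with $k=2$.

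Let $X=X_\Sigma$ be as in Lemma~\ref{lem:ambient}. Since $X$ is simply connected, Theorem~\ref{thm:attach} gives a Lagrangian cobordism $W:\Sigma\to S$ diffeomorphic to $W(B,e)$. By Lemma~\ref{lem:thicken}, it is a plus cobordism with kernel $\pi_1\Sigma$. Thus $W$ and $S$ are simply connected. By Lemmas~\ref{lem:plus}(1) and~\ref{lem:inherit}, $W$ is exact and spin and has vanishing Maslov class.

Finally, $(H\times D^{n-2})\cup_\Sigma W$ is simply connected and acyclic, has dimension at least $6$, and has simply connected boundary $S$. By the h-cobordism theorem it is a ball, so $S$ is diffeomorphic to $S^n$.
\end{proof}

\subsection{General plus cobordisms}\label{sec:plusproof}

The next lemma iterates a standard construction; compare~\cite[Lemma~3.1]{GR}.

\begin{lemma}\label{lem:codim2}
Let $L$ be a closed connected manifold of dimension $n\geq6$. There exist a closed connected $(n-2)$-manifold $V$ and an embedding $e:V\times\R^2\to L$ that induces an isomorphism of fundamental groups.
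\end{lemma}

\begin{proof}
Let $L_{(2)}$ be the union of the handles of index at most $2$ in an ordered handle decomposition of $L$. Then $L_{(2)}\to L$ is an isomorphism on $\pi_0$ and $\pi_1$. So is $\partial L_{(2)}\to L_{(2)}$, because the dual handles have index at least $n-2\geq3$. This argument needs only $n\geq5$, and it produces the two-sided hypersurface $\partial L_{(2)}$. Apply it again to $\partial L_{(2)}$ to obtain $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plus}]
Let $W$ be a plus cobordism starting at $L$, with kernel $P$. If $W$ is realized as a Lagrangian cobordism, its projection to $X$ extends the inclusion of $L$. So $P$ maps trivially to $\pi_1X$.

Conversely, suppose that $P$ maps trivially. Take $e:V\times\R^2\to L$ from Lemma~\ref{lem:codim2}, and regard $P$ as a subgroup of $\pi_1V$. Since $\dim V\geq5$, Lemma~\ref{lem:exist} gives a plus cobordism $B:V\to V'$ with kernel $P$ and with handles of index $2$ and $3$ only. It is admissible by Proposition~\ref{prop:admissible}(1). By Theorem~\ref{thm:attach}, $W(B,e)$ is realized as a Lagrangian cobordism. By Lemma~\ref{lem:thicken} it is a plus cobordism with kernel $P$, and its handles have index $2$ and $3$. So it is diffeomorphic to $W$ relative to $L$ by Lemma~\ref{lem:unique}. The last assertion follows from Lemmas~\ref{lem:plus}(1) and~\ref{lem:inherit}.
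\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
The fundamental group of a homology sphere $L$ is perfect. Apply Theorem~\ref{thm:plus} to a plus cobordism with kernel $\pi_1L$. The outgoing end is simply connected and has the homology of $L$.
\end{proof}

\subsection{Fundamental groups of exact cobordisms}

\begin{lemma}\label{lem:group}
Let $G_0\to G\leftarrow G_1$ be surjections of finitely presented groups with perfect kernels $K_0,K_1$. There exist a finitely presented group $\Gamma$ and perfect, finitely normally generated normal subgroups $P_0,P_1\subset\Gamma$ such that the given diagram is isomorphic to
\[
\Gamma/P_0\longrightarrow\Gamma/P_0P_1\longleftarrow\Gamma/P_1.
\]
\end{lemma}

\begin{proof}
Let $\Pi=G_0\times_GG_1$. It is generated by lifts of generators of $G_0$, lifts of generators of $G_1$, and the elements $(k,1)$, where $k$ ranges over a finite set of normal generators of $K_0$. Choose a surjection $F\to\Pi$ from a finitely generated free group, and let $R_i$ be the kernel of $F\to G_i$. Then
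\[
F/(R_0\cap R_1)=\Pi,\qquad F/R_0R_1=G,\qquad R_i/(R_0\cap R_1)\cong K_{1-i}.
\]
Choose finitely many normal generators $r_{ij}$ of $R_i$. Since $K_{1-i}$ is perfect, we can write $r_{ij}=c_{ij}d_{ij}$ with $c_{ij}\in[R_i,R_i]$ and $d_{ij}\in R_0\cap R_1$. Let $\Gamma$ be the quotient of $F$ by the normal closure of all the $d_{ij}$, and let $P_i$ be the image of $R_i$. The normal generators of $P_i$ lie in the normal subgroup $[P_i,P_i]$, so $P_i$ is perfect. The quotients are as stated because $d_{ij}\in R_0\cap R_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Suppose (1) holds. For an exact spin cobordism with vanishing Maslov class, Su\'arez proved that
\[
H_*(W,L_i;\Z[\pi_1W])=0,\qquad i=0,1.
\]
This is~\cite[Theorem~2.1]{Su}, together with the identification of Floer homology with singular homology in the exact case. It makes no assumption on fundamental groups. It follows that the preimage of $L_i$ in the universal cover of $W$ is connected and has $H_1=0$, which is (2).

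Suppose (2) holds, and take $\Gamma,P_0,P_1$ from Lemma~\ref{lem:group}. Let $L$ be the boundary of a regular neighborhood of a presentation complex of $\Gamma$ in $\R^{n+1}$. It is a closed spin $n$-manifold with $\pi_1L=\Gamma$. Let $X_L$ be as in Lemma~\ref{lem:ambient}. Lemma~\ref{lem:exist} and Theorem~\ref{thm:plus} give Lagrangian plus cobordisms $W_i:L\to L_i$ with kernel $P_i$.

Reverse $W_0$ by pulling it back along $t\mapsto1-t$, and concatenate the result with $W_1$ along the cylindrical end $L$. This gives a Lagrangian cobordism $W:L_0\to L_1$. We have $\pi_1L_i=\pi_1W_i=\Gamma/P_i$, and $\pi_1W=\Gamma/P_0P_1$ by van Kampen's theorem. The inclusion $L\to W$ is a homology isomorphism. So $W$ is exact and spin and has vanishing Maslov class by Lemma~\ref{lem:inherit}.
\end{proof}

\appendix

\section{Smooth plus cobordisms}\label{app}

The following two facts are classical; see~\cite[Section~3]{GT}. We recall their proofs in the smooth category. Throughout, $\Z G$ is the group ring of the fundamental group $G$ of the cobordism. By duality~\cite{Mi2}, the complex $C_*(W,L;\Z G)$ of a cobordism $W:L\to L'$ is acyclic with zero Whitehead torsion if and only if $C_*(W,L';\Z G)$ is.

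\begin{lemma}\label{lem:exist}
Let $V$ be a closed connected manifold of dimension $d\geq5$, and let $P\subset\pi_1V$ be a perfect, finitely normally generated normal subgroup. There is a plus cobordism $B:V\to V'$ with kernel $P$ and with handles of index $2$ and $3$ only.
\end{lemma}

\begin{proof}
Represent normal generators of $P$ by $k$ disjoint embedded circles. Their normal bundles are trivial, since $w_1$ vanishes on a perfect group. Attach $2$-handles along them to obtain $B_2:V\to V_2$, with $\pi_1B_2=G=\pi_1V/P$. The dual handles have index $d-1\geq4$, so $V_2\to B_2$ is an isomorphism on $\pi_1$ and $\pi_2$. The exact sequence
\[
\pi_2B_2=H_2(B_2;\Z G)\to H_2(B_2,V;\Z G)\to H_1(V;\Z G)=P/[P,P]=0
\]
gives classes $\alpha_1,\dots,\alpha_k\in\pi_2B_2$ that map to the cores of the handles. Changing the framing of the $i$-th handle leaves the homotopy type of $B_2$ unchanged and changes $w_2(\alpha_j)$ by $\delta_{ij}$. So we may assume that all $w_2(\alpha_i)$ vanish.

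Since $d\geq5$, the classes $\alpha_i$ are represented by disjoint embedded spheres in $V_2$ with trivial normal bundles. Attach $3$-handles along them to obtain $B:V\to V'$. The only differential of $C_*(B,V;\Z G)$ is the identity matrix. All dual handles have index at least $3$, so $\pi_1V'\cong G$. By duality, $V'\to B$ is a simple homotopy equivalence.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $W_0:L\to L_0'$ and $W:L\to L'$ be plus cobordisms of dimension at least $7$ with the same kernel. Suppose that $W_0$ has handles of index $2$ and $3$ only. Then $W_0$ and $W$ are diffeomorphic relative to $L$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:plus}(3) and (4), an identification of collars of $L$ extends to a map $W_0\to W\setminus L'$ covered by a fiberwise isomorphism of tangent bundles. Since $W_0$ has no handles of top index, Smale--Hirsch theory~\cite{EM} deforms this map, relative to a collar, to an immersion that sends $W_0\setminus L$ to the interior of $W$. The cores of the handles have dimension at most $3$. By general position we may assume that the immersion is injective on the union of $L$ and the cores, and hence on a neighborhood of this union. Shrinking $W_0$ into that neighborhood gives an embedding $W_0\subset W$ relative to $L$. It is an isomorphism on $\pi_1$ because the kernels agree.

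Let $W_1:L_0'\to L'$ be the closure of the complement. Since $\pi_1L_0'\cong\pi_1W_0$, van Kampen's theorem gives $\pi_1W_1\cong\pi_1W$. So both ends of $W_1$ induce isomorphisms on $\pi_1$. The complexes of $(W_0,L)$ and $(W,L)$ over $\Z G$ are acyclic with zero torsion, and hence so is that of $(W_1,L_0')$. By the s-cobordism theorem, $W_1$ is a collar.
\end{proof}

\end{document}
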